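\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\D{\mathcal D}
\def\B{\mathcal B}
\def\la{\lambda}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}
\def\wt{\operatorname{wt}}
\newcommand{\ha}[1]{\langle#1\rangle}

\title[Schur indices in quantum Teichm\"uller theory]{The infrared formula for Schur indices and Wilson loops in simply-laced quantum Teichm\"uller theory}
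\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higher Teichm\"uller theory attaches to a group $G$ and a marked surface a quiver, and hence a Donaldson--Thomas series $\E$. Conjectures of C\'ordova--Shao and C\'ordova--Gaiotto--Shao predict that the trace of $\E\overline\E$, with or without a line operator, is an amplitude of $q$-deformed two-dimensional Yang--Mills theory. We prove this for every simply-laced $G$, for surfaces of any genus with punctures and marked boundary, and with Wilson loops in arbitrary representations inserted along isolatable curves. Closed surfaces with one puncture and the thrice-punctured sphere are excluded. The proof has two ingredients: (1) a state sum for $\E$, with a copy of $U_q(\mathfrak n)$ on each edge of a triangulation; and (2) a Peter--Weyl decomposition which turns the square of this state sum into a lattice gauge theory.
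\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fock and Goncharov attached to an adjoint semisimple group $G$ and a marked surface $S$ a cluster Poisson variety of decorated local systems and a quantization $\mathbb L_{G,S}$ \cite{FG06,FG09}. Goncharov and Shen completed the construction in all Dynkin types \cite{GS19}. These quantizations have always been expected to form a topological field theory. Schrader and Shapiro \cite{SS25} proved an algebraic form of this expectation for $G=PGL_{n+1}$. If $S$ is cut along a simple closed curve $c$, then $\mathbb L_{G,S}$ can be recovered from the cut surface by diagonalizing the quantized traces of monodromy along $c$.

A field theory should also produce numbers, which glue by integration over the holonomy along $c$. There is a precise prediction for these numbers. An ideal triangulation of $S$ gives a quiver, a lattice $\Gamma$ spanned by its mutable vertices, and a quantum torus with basis $X_\ga$. The quiver has a Donaldson--Thomas series $\E=\sum\E(\ga)X_\ga$, a finite product of quantum dilogarithms. Put $\overline\E=\sum\E(\ga)X_{-\ga}$ and $(q^2)_k=(q^2;q^2)_k$. Let $f$ be the dimension of the radical of the skew form on $\Gamma\otimes\mathbb Q$, and set
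$$
\Tr X_\ga=\begin{cases}(q^2)_\infty^{\rk\Gamma-f}X_\ga&\text{if $\ga$ lies in the radical},\\0&\text{otherwise.}\end{cases}
$$

\begin{conjecture}[\cite{CS16,CGS16}]\label{conj}
For a line operator $H$, the sum $\Tr(H\E\overline\E)$ converges $q$-adically and equals the Schur index, in the presence of $H$, of the class $\mathcal S$ theory of $(G,S)$.
\end{conjecture}

The Schur index of such a theory is the amplitude of $S$ in $q$-deformed Yang--Mills theory \cite{GRRY,TW15}. The conjecture thus equates a sum over a lattice, whose rank is of the order of $\dim G$ times the number of triangles, with a sum over dominant weights. It grew out of \cite{CNV}, and it underlies the approach to complex Chern--Simons theory in \cite{GT24,Gai26}. The published evidence known to us consists of expansions to finite order in $q$ and of identities for particular families of quivers, mostly with $G=PGL_2$; see \cite{CS16,CGS16,FL19}.

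To state our result, let $G$ be simple and simply-laced, with simple roots $\al_i$, $i\in I$, normalized by $(\al_i,\al_i)=2$. Let $V_\la$ be the irreducible $U_q(\mathfrak g)$-module of highest weight $\la$, and $\ch_\la$ its character. Put
$$
\Delta(z)=\prod_{\al>0}(q^2z^\al;q^2)_\infty,\qquad
d_\la=(-1)^{2(\rho,\la)}\,\frac{\prod_{\al>0}(1-q^{2(\rho,\al)})}{(q^2)_\infty^{|I|}}\,\dim_qV_\la .
$$
We write $T_{w_0}$ for the longest element of the quantum Weyl group, normalized in \eqref{eq:Tw0}. By Lemma~\ref{lem:labels}, the central monomials have the form $\prod z_p^{\mu_p}\prod z_b^{\mu_b}$. Here $p$ runs over the punctures and $b$ over the boundary components. We denote by $m_b\geq1$ the number of marked points on $b$.

Suppose that an oriented simple closed curve $c$ passes through each triangle at most once. The Fock--Goncharov formula for the trace of monodromy in a representation $V$ then has a standard quantization $H_V(c)$, recalled in Definition~\ref{def:H}. Such a triangulation can be found whenever $c$ is isolatable in the sense of \cite{SS25}, by surrounding $c$ with an annulus of triangles. For $G=PGL_2$, the two-dimensional $V$ and an annulus of two triangles, $H_V(c)$ is the Hamiltonian $H_1(c)$ of \cite{SS25}.

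\begin{maintheorem}
Let $S$ be a connected marked surface with an ideal triangulation without self-folded triangles. If $S$ is closed, assume that it has at least two punctures, and at least four if it is a sphere. Take a possibly empty collection of disjoint oriented simple closed curves $c$ which together pass through each triangle at most once. Color them by irreducible modules $V_c$, and put $H=\prod_cH_{V_c}(c)$. Then the coefficients of $\E$ and of $H\E$ tend to zero, and
\begin{multline}\label{eq:main}
\Tr(H\E\overline\E)=\frac1{(q^2)_\infty^f\prod_p\Delta(z_p)\Delta(z_p^{-1})}\sum_{(\la_\Sigma)}\ \prod_c\big[V_{\la_{c,\mathrm{right}}}\otimes V_c:V_{\la_{c,\mathrm{left}}}\big]\\
\times\prod_\Sigma\Big(d_{\la_\Sigma}^{\chi(\Sigma)}\prod_{p\in\Sigma}\ch_{\la_\Sigma}(z_p)\prod_{b\subset\Sigma}\tr_{V_{\la_\Sigma}}\big(z_bT_{w_0}^{m_b}\big)\Big).
\end{multline}
Here $\Sigma$ runs over the regions into which the curves cut the punctured surface, and each region carries a dominant weight $\la_\Sigma$.
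\end{maintheorem}

The right hand side is the Yang--Mills amplitude with Wilson loops. Its boundary factors are the wave functions of irregular singularities, as proposed for $PGL_2$ in \cite{BN16}. For $G=PGL_2$ and a pentagon, \eqref{eq:main} is a form of a Rogers--Ramanujan identity. For $G=PGL_2$ and an annulus with one marked point on each side, with an adjoint loop, both sides begin with $-2q^2$.

Orthogonality of characters turns the theorem into a numerical counterpart of the cutting isomorphism of \cite{SS25}.

\begin{cor}
Cut $S$ along one curve $c$ as above. Let $S'$ be the result, with the two new boundary circles shrunk to punctures, and suppose that the theorem applies to its components. Write $\mathcal I_{S'}(z_{\mathrm{left}},z_{\mathrm{right}})$ for the product of their traces $\Tr(\E\overline\E)$. Then
$$
\Tr\big(H_V(c)\E\overline\E\big)=\frac{(q^2)_\infty^{2|I|}}{|W|}\oint\ch_V(z)\,\Delta(z)^2\Delta(z^{-1})^2\prod_\al(1-z^\al)\;\mathcal I_{S'}(z^{-1},z),
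$$
where $\al$ runs over all roots and $\oint$ denotes the constant term in $z$.
\end{cor}

Some restriction on $S$ is necessary. For $PGL_2$, a closed surface with one puncture has no reddening sequence, and for the thrice-punctured sphere \eqref{eq:main} is false. We do not treat networks with junctions, or non-isolatable curves. For such line operators Conjecture~\ref{conj} is not settled here.

Let us outline the proof. In Section~\ref{sec:words} we write the Donaldson--Thomas series of a positive word as a vacuum matrix element of vertex operators on $\F=U_q(\mathfrak n)$. In Section~\ref{sec:statesum} we deduce that a triangle determines a tensor with one leg in $\F$ for each side. Theorem~\ref{thm:statesum} shows that contracting these tensors over $S$ gives $\E\prod_p\Delta(z_p)$. The trace involves two copies of this state sum, so each edge carries $\F\otimes\F$. In Section~\ref{sec:double} we decompose this space as $\bigoplus V_\la\otimes V_\la$, and find that the doubled triangle is the trace of a product of three matrices. In Section~\ref{sec:wilson} we insert Wilson loops by enlarging the Dynkin diagram.

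Several ideas come from earlier work. We use Kashiwara's $q$-bosons \cite{Kas91} and Feigin's homomorphism \cite{Ber96}. Section~\ref{sec:double} is modelled on three facts about compact quantum groups: the representation theory of their function algebras \cite{LS91}, its realization on $\F$ \cite{KOY13}, and the formula for the Haar state \cite{RY01}. We prove what we need of these directly. The final contraction is that of $q$-deformed lattice gauge theory \cite{BR95}.

\section{Donaldson--Thomas series and their mutations}

\subsection{Conventions}
We work over the completed field of real Puiseux series in $q$, ordered so that $q$ is a positive infinitesimal. A series converges if and only if its terms tend to zero, and $|\sum x_j^2|=\max|x_j|^2$. A direct sum of finite-dimensional spaces with positive definite forms has an orthonormal basis. Its completion consists of the vectors whose coordinates tend to zero. Tensors whose entries tend to zero may be contracted in any order and in any orthonormal basis.

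A quiver gives a lattice with basis $e_j$ and a skew form. We put $X_\ga X_{\ga'}=q^{\ha{\ga,\ga'}}X_{\ga+\ga'}$. A \emph{series} is a sum $Y=\sum_{\ga\geq0}Y(\ga)X_\ga$. The quantum dilogarithm is
$$
\Psi(x)=\prod_{k\geq0}(1+q^{2k+1}x)^{-1}=\sum_k\psi_kx^k,\qquad\psi_k=(-q)^k/(q^2)_k .
$$
It satisfies $\Psi(u+v)=\Psi(v)\Psi(u)$ whenever $uv=q^2vu$. Mutation at $k$ replaces the basis by $e_k'=-e_k$ and $e_j'=e_j+[\ha{e_j,e_k}]_+e_k$.

If a quiver $Q$ has a reddening sequence, then $\E_Q$ is the ordered product of dilogarithms along it. A green $c$-vector $v$ contributes $\Psi(X_v)$, and a red one contributes $\Psi(X_{-v})^{-1}$. We use the following facts \cite{KS08,Kel11,Mul16,GS18}.
\begin{itemize}
\item The product does not depend on the sequence.
\item Mutations, full subquivers and the opposite of $Q$ also have reddening sequences.
\item The series of the opposite quiver has the same coefficients. That of a full subquiver is obtained by setting the other variables to zero.
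\item One has $\Psi(X_{e_k})^{-1}\E_Q=\E_{\mu_kQ}\Psi(X_{-e_k})^{-1}$, and this element is supported in both positive cones.
\end{itemize}

\subsection{Mutable series}
Fix a vertex $k$. A \emph{line} is a coset of $\Z e_k$. On a line put
$$
a_\pm=\sum_j[\pm\ha{e_j,e_k}]_+\ga_j,\qquad a=|a_+-a_-|,\qquad d=\min(a_+,a_-).
$$

\begin{defn}
A series $Y$ is \emph{mutable} at $k$ if on every line
$$
\sum_{\ga_k}Y(\ga)x^{\ga_k}=P(x)\Psi(q^ax)
$$
with $P$ a polynomial of degree at most $d$. In that case $\mu_kY$ is the series for $\mu_kQ$ obtained by replacing $P(x)$ with $x^dP(1/x)$.
\end{defn}

We allow frozen vertices, and vector-valued coefficients. Mutability survives the identification of frozen vertices, provided that no arrows at $k$ cancel.

\begin{lemma}\label{lem:mut}
\begin{enumerate}
\item If $Y$ is mutable, then $\mu_kY=\Psi(X_{e_k})^{-1}Y\Psi(X_{-e_k})$.
\item The series $\E_Q$ is mutable at every vertex, and $\mu_k\E_Q=\E_{\mu_kQ}$.
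\item Mutation preserves $\sup|Y(\ga)|$ on each line. It preserves the sums $\sum_\ga Y(\ga+\de)Y'(\ga)$ over a line whenever $\ha{\de,e_k}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=a_--a_+$. Left multiplication by $\Psi(X_{e_k})$ multiplies the generating function of a line by $\Psi(q^bx)$. Right multiplication by $\Psi(X_{-e_k})$ multiplies it by $\Psi(q^b/x)$. Part (1) now follows from
$$
\Psi(q^ax)/\Psi(q^{-a}x)=x^a\,\Psi(q^a/x)/\Psi(q^{-a}/x).
$$
The wall-crossing formulas for $Q$ and for its opposite write the generating function of $\E_Q$ as $P_\pm(x)\Psi(q^{\pm b}x)$ with $\deg P_\pm\leq a_\pm$. This gives (2). Finally, up to a shift, mutation multiplies the generating function by $\Psi(q^a/x)/\Psi(q^ax)$. This element lies in $1+q\Z[x^{\pm1}][[q]]$ and is inverted by $x\mapsto1/x$, which gives (3).
\end{proof}

\subsection{Theta expansions}
Let $Q$ have a reddening sequence. We recall the properties of the quantum theta functions $\vartheta_g$ \cite{GHKK,DM21}. They are Laurent polynomials in every chart, with positive bar-invariant coefficients, and they mutate by conjugation with $\Psi(X_{e_k})^{-1}$. In each chart $\vartheta_g$ equals $X_g$ plus higher terms, where $g$ now denotes the coordinates of the tropical point in that chart. For $\de$ in the radical, $\vartheta_{g+\de}=X_\de\vartheta_g$. On the line through $g$, the function $\vartheta_g$ is a monomial in one of the two charts related by $\mu_k$; which one depends only on the sign of $\ha{g,e_k}$.

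By triangularity, every series has a unique expansion $Y=\sum_{g\geq0}y_g\vartheta_g\E$. We call the $y_g$ its \emph{theta coefficients}.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item If $Y$ is mutable at $k$, then $Y$ and $\mu_kY$ have the same theta coefficients.
\item If $g\geq0$ both in some chart and at the end of a reddening sequence starting there, then $g=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The series $F=Y\E_Q^{-1}$ and $F'=(\mu_kY)\E_{\mu_kQ}^{-1}$ have finitely many terms on each line, and $F'=\Psi(X_{e_k})^{-1}F\Psi(X_{e_k})$. Take a minimal line meeting the support of $F$. Using the chart in which the theta functions are monomials on this line, write the restriction of $F$ to it as a finite combination of restrictions of the $\vartheta_g$. The same combination represents $F'$ there. Comparing lowest terms shows that all these $g$ are nonnegative in both charts. Subtract the combination and continue by induction.

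(2) Identify the two lattices by means of $c$-vectors. In the second chart $\vartheta_g$ becomes $\E^{-1}\vartheta_g\E$, which contains $X_g$. By assumption it is supported in the negative cone of the first chart. So $g\leq0$.
\end{proof}

\section{Vertex operators for positive words}\label{sec:words}

\subsection{Quivers from words}
Let $\beta=(i_1,\dots,i_m)$ be a word containing every letter of $I$. Its lattice consists of the sequences $\ga=(\nu_0,\dots,\nu_m)$ in the root lattice with $\nu_k-\nu_{k-1}\in\Z\al_{i_k}$. The skew form is
\begin{equation}\label{eq:form}
\ha{\ga,\ga'}=\tfrac12\sum_k\big((\nu_{k-1},\nu_k')-(\nu_k,\nu_{k-1}')\big).
\end{equation}
The occurrences of $i$ cut $\{0,\dots,m\}$ into segments, which form the $i$-th \emph{row}. The basis vector of a segment equals $\al_i$ on it and $0$ elsewhere. The two outer segments of each row are frozen. This is the usual quiver $Q_\beta$ of \cite{FG06a}. Reversing the word gives the opposite quiver.

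Let $r(\mu)$ be the constant sequence $\mu$, and put $r_i=r(\al_i)$. Let $x_k$ be the sequence equal to $\al_{i_k}$ from position $k$ on and to $0$ before. Then
\begin{equation}\label{eq:pairings}
\ha{r(\mu),\ga}=\tfrac12(\mu,\nu_m-\nu_0),\qquad\ha{x_k,\ga}=\tfrac12(\al_{i_k},\nu_m-\nu_k-\nu_{k-1}).
\end{equation}
In particular $\ha{x_j,x_k}=\frac12(\al_{i_j},\al_{i_k})$ for $j<k$. The \emph{potentials} are
$$
W_i=\sum_{i_k=i}X_{x_k},\qquad W_i^*=\sum_{i_k=i}X_{r_i-x_k}.
$$
The \emph{row sequence} consists of the mutations at the mutable vertices of row $i_m$, from right to left.

\begin{lemma}\label{lem:row}
The row sequence turns $W_{i_m}$ into the monomial $X_{x_m}$. Moreover,
$$
\E_\beta=\Psi(Y_m)\cdots\Psi(Y_1),\qquad Y_k=\sum_{j<k,\ i_j=i_k}X_{x_j-x_k}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:pairings}, the successive $c$-vectors are $x_a-x_m$, where $a$ runs backwards over the earlier occurrences of $i_m$. Indeed, the only mutable basis vectors pairing positively with $x_a-x_m$ are the preceding segment of the row and the vector just mutated. Each step removes the term $X_{x_a}$ from $W_{i_m}$, because $\Psi(X_v)^{-1}(X_u+X_{u+v})\Psi(X_v)=X_u$ when $\ha{u,v}=-1$.

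At the end, the mutable basis consists of that of the shortened word and one red vector. Repeating the procedure gives the maximal green sequence of \cite{SW21}. The dilogarithms of the row sequence of the letter $k$ multiply to $\Psi(Y_k)$.
\end{proof}

\subsection{The Fock space}
Let $\F=\bigoplus\F_\nu$ be the algebra generated by $\theta_i$, $i\in I$, subject to the $q$-Serre relations. Write $L_i$ and $R_i$ for left and right multiplication by $\theta_i$. Let $k_i$ act on $\F_\nu$ by $q^{-(\al_i,\nu)}$. After rescaling, Kashiwara's form \cite{Kas91} is positive definite, has $(1,1)=1$, and satisfies
\begin{equation}\label{eq:boson}
\begin{gathered}
L_i^\dagger L_j=q^{-(\al_i,\al_j)}L_jL_i^\dagger+\de_{ij}(q^{-2}-1),\qquad\text{and the same for }R,\\
[L_i^\dagger,R_j]=[R_i^\dagger,L_j]=\de_{ij}(q^{-2}-1)k_i .
\end{gathered}
\end{equation}
Put $\al_{i^*}=-w_0\al_i$. The anti-automorphism $\sigma\colon\theta_i\mapsto\theta_{i^*}$ is an isometry. We also use the \emph{gluing form} $\{u,v\}=(-1)^{(\rho,\nu)}(u,v)$ on $\F_\nu$.

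For fixed $i$, the space $\F$ is an orthogonal sum of strings generated by $\ker L_i^\dagger$. Each has an orthonormal basis $|s\rangle$, $s\geq0$, with $L_i|s\rangle=q^{-s-1}\sqrt{1-q^{2s+2}}\,|s+1\rangle$.

\subsection{Vertex operators}
Define $B_i=\sum_{t\in\Z}B_{i,t}$ by
\begin{equation}\label{eq:B}
\sum_tq^{-t^2/2}B_{i,t}\,y^t=\Psi(L_iy)\Psi(-L_i^\dagger y^{-1}).
\end{equation}

\begin{lemma}\label{lem:B}
On each string,
$$
\langle s|B_i|t\rangle=(-1)^s\frac{q^{st+(s+t)/2}}{\sqrt{(q^2)_s(q^2)_t}} .
$$
In particular, $B_i$ is symmetric for the gluing form, and $\|B_{i,t}\|\leq|q|^{|t|/2}$. Furthermore,
$$
[B_j,R_i]=[B_j,R_i^\dagger]=\de_{ij}\,q^{-1/2}k_i^{1/2}B_ik_i^{1/2}.
$$
\end{lemma}

\begin{proof}
Expand \eqref{eq:B} and use the $q$-Chu--Vandermonde sum
\begin{equation}\label{eq:chu}
\sum_j\frac{(-1)^jq^{j(j-1)}}{(q^2)_j(q^2)_{s-j}(q^2)_{t-j}}=\frac{q^{2st}}{(q^2)_s(q^2)_t}.
\end{equation}
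By \eqref{eq:boson}, $[\Psi(-L_i^\dagger y^{-1}),R_i]=q^{-1}y^{-1}\Psi(-L_i^\dagger y^{-1})k_i$. Hence $[B_{i,t},R_i]=q^{-t-3/2}B_{i,t+1}k_i$, which is the first commutator. The second is its transpose for the gluing form.
\end{proof}

Let $1_\nu$ be the projection to $\F_\nu$. Define an operator-valued series $M=M_\beta$ by
$$
M(\ga)=1_{\nu_m}B_{i_m}1_{\nu_{m-1}}\cdots1_{\nu_1}B_{i_1}1_{\nu_0}.
$$
Let $\Phi_\beta$ be the $\F$-valued series obtained by applying $M$ to $1\in\F$.

\begin{prop}\label{prop:word}
\begin{enumerate}
\item We have $\Phi_\beta=\Theta_\beta\E_\beta$, where
$$
\Theta_\beta=\sum_{s_1,\dots,s_m\geq0}\Big(\prod_k\psi_{s_k}q^{s_k^2/2}\Big)\theta_{i_m}^{s_m}\cdots\theta_{i_1}^{s_1}X_{\sum s_kx_k}.
$$
In particular, $\E_\beta(\ga)=(1,M(\ga)1)$.
\item The following \emph{corner relations} hold:
\begin{align}
M(\ga)R_i-R_iM(\ga-r_i)&=q^{(1-(\al_i,\nu_0))/2}(M\,W_i^*)(\ga),\label{eq:a}\\
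M(\ga-r_i)R_i^\dagger-R_i^\dagger M(\ga)&=q^{(1-(\al_i,\nu_m))/2}(W_i\,M)(\ga).\label{eq:b}
\end{align}
\item If $\nu=\al_{j_1}+\dots+\al_{j_s}$, then $\{\theta_{j_1}\cdots\theta_{j_s},\Theta_\beta\}=q^{-(\nu,\nu)/4}W_{j_s}\cdots W_{j_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $A_k^+=L_{i_k}X_{x_k}$ and $A_k^-=-L_{i_k}^\dagger X_{-x_k}$. For $\nu=\sum t_k\al_{i_k}$ we have
$$
X_{t_mx_m}\cdots X_{t_1x_1}=q^{-(\nu,\nu)/4+\sum t_k^2/2}X_{\sum t_kx_k}.
$$
So (1) says that applying $\Psi(A_k^+)\Psi(A_k^-)$ to $1$, for $k=1,\dots,m$ in turn, gives $\Psi(A_m^+)\cdots\Psi(A_1^+)1\cdot\E_\beta$.

For $j<k$, relation \eqref{eq:boson} gives $[A_k^-,A_j^+]=\de_{i_ji_k}(q-q^{-1})X_{x_j-x_k}$. Therefore
$$
A_k^-\Psi(A_j^+)=\Psi(A_j^+)\big(A_k^-+\de_{i_ji_k}X_{x_j-x_k}\big).
$$
If $i_j=i_k$, then $X_{x_j-x_k}$ commutes with $A_l^+$ for $l<j$. Thus moving $A_k^-$ through $\Psi(A_{k-1}^+)\cdots\Psi(A_1^+)$ turns it into $A_k^-+Y_k$. Since $A_k^-$ kills $1$ and $q$-commutes with $Y_k$, the factor $\Psi(A_k^-)$ becomes $\Psi(Y_k)$. Lemma~\ref{lem:row} now proves (1).

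For (2), commute $R_i$ or $R_i^\dagger$ through the product using Lemma~\ref{lem:B}. Each occurrence of $i$ gives one term, whose power of $q$ is identified by \eqref{eq:pairings}. Part (3) follows by applying \eqref{eq:b} to $1$ repeatedly.
\end{proof}

The relations \eqref{eq:a} and \eqref{eq:b} persist under mutation, with $W_i$ mutated as usual and $W_i^*$ obtained from it by $X_\ga\mapsto X_{r_i-\ga}$. This follows from Lemma~\ref{lem:mut}(1), since $r_i$ is orthogonal to the mutable vertices.

If $\beta$ contains a reduced word for $w_0$, then the monomials in $\Theta_\beta$ span $\F$ \cite{Ber96}. Since $\E_\beta$ is invertible, \emph{the coefficients of $\Phi_\beta$ then span $\F$.}

\section{A state sum for the Donaldson--Thomas series}\label{sec:statesum}

\subsection{Quivers from triangulations}
We need four facts from \cite{FG06,FG06a,GS18,GS19,IIO21}.

\smallskip\noindent
(T1) Choose a corner of a triangle, its \emph{apex}, and a reduced word $\mathbf i$ for $w_0$. The quiver of the triangle is $Q_{\mathbf i}$, read counterclockwise about the apex, together with $|I|$ frozen vertices on the opposite side. The vertices on a side are numbered by $I$ from either endpoint, and the two numberings differ by $i\mapsto i^*$. The quiver of a surface is obtained by amalgamation. So a fan of triangles about a common apex gives the quiver of the concatenated word, apart from the vertices on the sides opposite the apex.

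\smallskip\noindent
(T2) A change of apex or word, and a flip, are realized by mutations at interior vertices of the triangle or quadrilateral concerned. These mutations commute with amalgamation as long as no self-folded triangle occurs. Any two triangulations without self-folded triangles are joined by flips through such triangulations \cite{LF16}.

\smallskip\noindent
(T3) Flip the diagonal of a fan of two triangles, so that its apex becomes a corner of a single triangle. Then the $r_i$ and $W_i$ of the fan become those of this triangle. In particular, the $r_i$ of a triangle are orthogonal to the side opposite its apex. For $q=1$ this expresses the invariance of the monodromy around the corner. The quantum statement follows, since $W_i$ is a theta function by Lemma~\ref{lem:row} and its classical coefficients equal $1$.

\smallskip\noindent
(T4) For a puncture $p$, let $z_p^\mu$ be the central monomial whose exponent is the sum of the vectors $r(\mu)$ of all corners at $p$. The Weyl group acts at $p$ by cluster transformations, in the standard way on $z_p$ and trivially on the other $z_{p'}$. If the triangles at $p$ form a punctured polygon with distinct sides, the action is realized by mutations inside it. Suppose that $S$ is closed as in the Main Theorem, or has boundary with at least three marked points on each component. Then the Donaldson--Thomas transformation is a cluster transformation. It is the composite of a mapping class, the Dynkin involution, and $w_0$ at all punctures. So a reddening sequence ends at a triangulation chart twisted by these elements $w_0$.

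\subsection{Polygons}
We attach a copy of $\F$ to each edge $\ell$ with a chosen endpoint. Changing the endpoint acts by $\sigma$. The coordinates of $\ga$ on $\ell$ form an element $\ga|_\ell$ of the root lattice.

\begin{prop}\label{prop:polygon}
For every polygon $\Pi$ and every seed in the mutation class of its quiver there is a series $C_\Pi$ with $C_\Pi(\ga)\in\bigotimes_\ell\F_{\ga|_\ell}$, where $\ell$ runs over the sides. These series have the following properties.
\begin{enumerate}
\item They are mutable at interior vertices, and are related by mutation.
\item Gluing two polygons along a side corresponds to contracting with the gluing form.
\item Consider a fan with word $\beta$, and let $\ga$ vanish on the sides opposite the apex. Then $C_\Pi(\ga)$, regarded as an operator by means of the gluing form, is $M_\beta(\ga)$.
\end{enumerate}
\end{prop}

\begin{proof}
First we treat a single side $\ell$, with an endpoint $p$. Triangulate $\Pi$ by the fan at $p$, read its word $\beta$ towards $\ell$, and put $\Phi_\Pi=\Phi_\beta$. If the reading is clockwise, the quiver is opposite to $Q_\beta$, which does not affect coefficients. Proposition~\ref{prop:word}(1) and the symmetry of $B_i$ give
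\begin{equation}\label{eq:glue}
\E_{\Pi_1\cup_\ell\Pi_2}(\ga)=\{\Phi_{\Pi_1}(\ga|_{\Pi_1}),\Phi_{\Pi_2}(\ga|_{\Pi_2})\}.
\end{equation}
The coefficients of $\Phi_{\Pi_2}$ span $\F$, so $\Phi_{\Pi_1}$ is determined by the left hand side. By Lemma~\ref{lem:mut}(2), it is therefore mutable at all interior vertices. It extends uniquely to all seeds so that \eqref{eq:glue} continues to hold.

Next we compare the two endpoints of $\ell$. Unfreeze the vertex $j$ of $\ell$, which amounts to appending the letter $j$. The part of the resulting Donaldson--Thomas series which is linear in this vertex is $\psi_1G_j$, where $G_j=W_j\E$. So $G_j$ does not depend on the endpoint. By Proposition~\ref{prop:word}(3),
$$
\{\theta_{j_1}\cdots\theta_{j_s},\Phi_\Pi\}=q^{-(\nu,\nu)/4}\,G_{j_s}\E^{-1}G_{j_{s-1}}\E^{-1}\cdots\E^{-1}G_{j_1}.
$$
This formula is preserved by mutation. For the other endpoint the word is read in the opposite sense, so the formula holds with the order of the factors reversed. Hence the two versions of $\Phi_\Pi$ differ by $\sigma$.

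Finally, let $\Pi^+$ be obtained by attaching a triangle, which we call an \emph{ear}, to each side of $\Pi$. Fix $\ga|_\Pi$. By \eqref{eq:glue}, as a function of the coordinates in any one ear, $\E_{\Pi^+}$ has the form $\{u,\Phi_{\mathrm{ear}}\}$. A function of several variables which lies in a given finite-dimensional space in each variable lies in the tensor product of these spaces. So there is a unique $C_\Pi(\ga)$ whose contraction with all the $\Phi_{\mathrm{ear}}$ is $\E_{\Pi^+}$.

Property (1) follows from Lemma~\ref{lem:mut}(2). Property (2) follows from \eqref{eq:glue}, applied to the two polygons with ears on all their other sides. For (3), setting the coordinates of an ear and its base to zero removes that ear. What remains is a fan with word $\mathbf i\beta\mathbf i'$, to which Proposition~\ref{prop:word}(1) applies.
\end{proof}

Write $C$ for the series of a triangle. After choosing an apex, we regard it as an operator from the first side at the apex to the second, with a third leg on the opposite side.

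\begin{lemma}\label{lem:corner}
The series $C$ satisfies \eqref{eq:a} and \eqref{eq:b}. If the coordinates on the three sides are fixed, its coefficients tend to zero.
\end{lemma}

\begin{proof}
Attach an ear to the third side and flip it, to obtain a fan of two triangles. For this fan both assertions hold, by Proposition~\ref{prop:word}(2) and Lemma~\ref{lem:B}. Flip back, using (T3) and Lemma~\ref{lem:mut}(3). The potentials now involve only the triangle. Since the coefficients of $\Phi_{\mathrm{ear}}$ span $\F$, we may remove the ear.
\end{proof}

\begin{defn}
The \emph{state sum} $Z$ of a triangulated surface is the following series for its mutable lattice $\Gamma$. The coefficient $Z(\ga)$ is the contraction of the tensors $C(\ga|_{\text{triangle}})$ along the interior edges, with $1\in\F$ on the boundary edges.
\end{defn}

By Proposition~\ref{prop:polygon} and (T2), the state sums of different triangulations without self-folded triangles are related by mutation.

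\subsection{The punctured disk}

\begin{prop}\label{prop:disk}
For a once-punctured disk with four marked points, $Z=\Delta(z)\E$.
\end{prop}

\begin{proof}
Use the fan at the puncture. Its cyclic word $\beta$ may be taken to be a power of a bipartite Coxeter word. The lattice is cut out by $\nu_0=\nu_m$, and $Z(\ga)=\tr M_\beta(\ga)$.

\emph{The reflection $s_i$.} Fix $i$, rotate the word so that it ends with $i$, and write $r=r_i$, $x=x_m$ and $R=R_i$. Apply the row sequence, and denote by $M'$ and $Z'$ the results of mutating $M$ and taking its trace. Adjacent letters alternate in $\beta$. So by \eqref{eq:pairings}, gluing cancels arrows at a mutated vertex only at the last step, where the two ends of row $i$ cancel.

Let $v$ be the last $c$-vector. The final basis of the glued quiver contains $-v$ and $r-v$. Since $r$ is central, transposing these two vertices is an automorphism of the quiver. It is the reflection $s_i$ of \cite{IIO21}. The functional
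$$
h(\ga)=\tfrac12(\al_i,\nu_{m-1}+\nu_m)
$$
equals $-1$ and $1$ on these two vectors, and vanishes on the other basis vectors. Thus $s_i\ga=\ga-h(\ga)r$.

\emph{The trace along row $i$.} In the mutated seed $W_i=X_x$. Let $\pi$ be the projection to $\ker R^\dagger$. Fix $\ga$, write $h=h(\ga)$, and put
$$
M_{k,l}=\pi(R^\dagger)^kM'\big(\ga+kx+l(r-x)\big)R^l\pi .
$$
The corner relations give
$$
M_{k,l}=(q^{-2k}-1)M_{k-1,l-1}+q^{1/2-h-k-l}M_{k,l-1},\qquad M_{k,0}=-q^{1/2-h-k}M_{k-1,0}.
$$
With binomial coefficients taken in base $q^2$, the $q$-Pascal rule shows that
$$
M_{k,l}=(-1)^kq^{-h(k+l)-(k+l)^2/2}\sum_j(-1)^jq^{2hj+j(j-1)}\binom lj\frac{(q^2)_k}{(q^2)_{k-j}}\,M_{0,0}.
$$
Hence the diagonal block of $M'(\ga+lr)$ on $R^l\ker R^\dagger$ is $\phi_l(h)M_{0,0}$, where
$$
\phi_l(h)=\sum_{j=0}^l\frac{(-1)^jq^{-2hj-j(j-1)-2j(l-j)}}{(q^2)_j}\binom lj .
$$

If $h>0$, the term $j=l$ dominates and $|\phi_l(h)|\to\infty$. The coefficients of $M'$ have norm at most $1$ by Lemmas~\ref{lem:B} and~\ref{lem:mut}(3). So in this case $M_{0,0}=0$.

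In general, the generating function is
$$
\phi(h;y)=\sum_l\phi_l(h)y^l=\sum_j\frac{(-y)^jq^{-2hj-j(j-1)}}{(q^2)_j\prod_{s=0}^j(1-q^{-2s}y)} .
$$
It satisfies $\phi(h-1;y)=\phi(h;y)+\frac{q^{-2h}y}{1-y}\phi(h;q^{-2}y)$. By \eqref{eq:chu}, $\phi(0;y)=(q^2y;q^2)_\infty$. It follows by induction that
$$
\phi(h;y)=(q^2y;q^2)_\infty\sum_{j=0}^{-h}\binom{-h}jy^j\qquad\text{for }h\leq0 .
$$

\emph{Conclusion.} Put $\Delta_i=(q^2X_r;q^2)_\infty$. The polynomials above are palindromic, so $Z'/\Delta_i$ is invariant under $s_i$. In the final basis, all coordinates of its exponents are nonnegative, except possibly the coordinate along $-v$. By invariance, that one is nonnegative too. Therefore $Z/\Delta_i$ is mutable along the whole row sequence in the glued quiver. By Lemma~\ref{lem:theta}(1), its theta coefficients are $s_i$-invariant.

The series $\Delta(z)/\Delta_i$ is central and $s_i$-invariant. So the theta coefficients of $Z/\Delta(z)$ are invariant under every $s_i$. The element $w_0$ is a reddening sequence for this quiver \cite[Theorem 2]{IIO21}. By Lemma~\ref{lem:theta}(2), only $g=0$ contributes, and its coefficient is $1$.
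\end{proof}

\subsection{General surfaces}

\begin{theorem}\label{thm:statesum}
Under the hypotheses of the Main Theorem, $Z=\E\prod_p\Delta(z_p)$.
\end{theorem}

\begin{proof}
Both sides restrict to the full subquiver obtained by removing an ear. So we may add ears until (T4) applies. By Lemma~\ref{lem:theta}(1), the theta coefficients of $Z$ do not depend on the triangulation. Neither do those of $Y=Z/\prod_p\Delta(z_p)$.

Given a puncture $p$, choose a triangulation in which the triangles at $p$ form a bigon with distinct sides. Our hypotheses on $S$ allow this. Let $C_p$ be the contraction of its two triangles. Attaching two ears to the bigon gives the disk of Proposition~\ref{prop:disk}. Thus $C_p/\Delta(z_p)$ is determined by a Donaldson--Thomas series, just as $C_\Pi$ was. It is therefore mutable along the Weyl group action at $p$, and is preserved by it.

Hence the theta coefficients of $Z/\Delta(z_p)$ are invariant under this action. So are those of $Y$, because the other $z_{p'}$ are fixed. A point in their support is thus nonnegative in every triangulation chart, and in all Weyl twists of such charts. By (T4) and Lemma~\ref{lem:theta}(2), it is zero. Since $Y(0)=1$, we get $Y=\E$.
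\end{proof}

\section{Doubling and the Peter--Weyl decomposition}\label{sec:double}

\subsection{The doubled Fock space}
For weights $\mu',\mu$, let $\D_{\mu',\mu}$ be the space of finite rank operators on $\F$ of weight $\mu-w_0\mu'$, with the form $\tr(A^\dagger A')$. Put $\D=\bigoplus\D_{\mu',\mu}$. We regard $\D$ as $\F\otimes\F$ with a label at each end of an edge. The label $\mu$ sits at the chosen, or \emph{near}, endpoint, and $\mu'$ sits at the \emph{far} one. Let $\D^*$ be defined in the same way without the finiteness of rank.

For $A\in\D^*_{\mu',\mu}$ and $h=(\al_i,\mu)$, define $E_iA\in\D^*_{\mu',\mu+\al_i}$ and $F_iA\in\D^*_{\mu',\mu-\al_i}$ by
\begin{equation}\label{eq:EF}
\begin{aligned}
(q^{-1}-q)E_iA&=q^{(h+1)/2}R_iA-q^{-(h+1)/2}AR_i,\\
(q^{-1}-q)F_iA&=q^{(h-1)/2}R_i^\dagger A-q^{-(h-1)/2}AR_i^\dagger .
\end{aligned}
\end{equation}
This is the \emph{near action}. The \emph{far action} is given by the same formulas, with $L_{i^*}$ and $\mu'$ in place of $R_i$ and $\mu$.

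\begin{lemma}\label{lem:actions}
These are commuting actions of $U=U_q(\mathfrak g)$, and $E_i^\dagger=F_i$ on $\D$.
\end{lemma}

\begin{proof}
Adjointness is immediate, and \eqref{eq:boson} gives $[E_i,F_j]=\de_{ij}[h]_q$. Write $E_i=E_i'+E_i''$ as in \eqref{eq:EF}. Each family of summands satisfies the Serre relations, and $E_i'E_j''=q^{(\al_i,\al_j)}E_j''E_i'$. So the sums satisfy the Serre relations too, by the twisted coproduct of $\F$ \cite{Lus93}. The same holds for the $F_i$.

The only mixed commutators to check are those of a near $E_i$ with a far $F_{i^*}$, and their adjoints. By \eqref{eq:boson} each consists of two terms, which cancel because $A$ has weight $\mu-w_0\mu'$.
\end{proof}

Give $V_\la$ the positive form with $E_i^\dagger=F_i$, and fix a unit highest vector $v_\la$. Let $v_\la^-$ be the unit lowest vector which is a positive multiple of $F_{i_N}^{a_N}\cdots F_{i_1}^{a_1}v_\la$, for a reduced word of $w_0$. Here $N$ is the number of positive roots. Let $J$ be the orthogonal involution with $JF_i=E_{i^*}J$ and $Jv_\la=v_\la^-$.

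Let $\varepsilon$ act on the weight $\mu$ by $(-1)^{(\rho,\la-\mu)}$, and put $\{v,v'\}=(v,\varepsilon v')$. Let $\omega_\la\in V_\la\otimes V_\la$ be the inverse of this form. We abbreviate
$$
\zeta_\la=(-1)^{2(\rho,\la)},\qquad n_\la=\prod_{\al>0}(1-q^{2(\la+\rho,\al)}),\qquad\kappa_\la=(n_0\dim_qV_\la)^{1/2}=q^{-(\rho,\la)}n_\la^{1/2}.
$$

On an $i$-string of highest weight $l$, let $v_h$ be the unit vector of weight $h$ which is a positive multiple of a power of $F_i$ applied to $v_l$. Put
$$
T_iv_h=(-1)^{(l-h)/2}q^{(l(l+2)-h^2)/4}v_{-h}.
$$
These are Lusztig's operators $T'_{i,1}$ conjugated by $q^{\rho/2}$ \cite[5.2.2]{Lus93}, so they satisfy the braid relations. On the weight $\mu$,
\begin{equation}\label{eq:Tw0}
T_{w_0}=q^{((\la,\la+2\rho)-(\mu,\mu))/2}J\varepsilon .
\end{equation}
Indeed, both sides send $v_\la$ to $q^{(\rho,\la)}v_\la^-$, and both satisfy $E_{i^*}T=-q^{1-(\al_i,\mu)}TF_i$.

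Finally, let $\Omega_\mu\in\D_{w_0\mu,\mu}$ be the projection $1_0$, and let $\Omega=\sum_\mu\Omega_\mu$.

\begin{prop}\label{prop:PW}
The completion of $\D$ is the completed orthogonal sum of spaces $\D^\la=V_\la\otimes V_\la$. The far and near actions operate on the two factors. Moreover:
\begin{enumerate}
\item a vector of $\D^*$ which generates a finite-dimensional module under either action lies in $\bigoplus\D^\la$;
\item the component of $\Omega$ in $\D^\la$ is $\kappa_\la(T_{w_0}\otimes1)\omega_\la$;
\item changing the endpoint exchanges the two factors;
\item the gluing form of $\F\otimes\F$ restricts on $\D^\la$ to $\zeta_\la\{\,,\}\otimes\{\,,\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A bound.} Let $v\mapsto A_v$ be a map from some $V_\la$ to $\D^*$ which intertwines the near action and has fixed far label. Put $A=\sum_vq^{-2(\rho,\wt v)}A_v^\dagger A_v$, summed over an orthonormal weight basis. Formulas \eqref{eq:EF} give $AR_i=q^2R_iA$. So $A$ is a multiple of $q^{2(\rho,\nu)}$, and $A_v$ has norm $O(|q|^{(\rho,\nu)})$ on $\F_\nu$.

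The norm of $R_i$ on $\F_\nu$ is at most $|q|^{-(\rho,\nu)-1}$. Hence the $A_v$ lie in the completion, and $E_i$ and $F_i$ remain adjoint on them. The same holds for the far action. In particular, different isotypic components are orthogonal.

\emph{The spaces $\D^\la$.} The operator $\sigma_\la=q^{(\la+\rho,\nu)}\in\D^*_{w_0\la,\la}$ is highest for the near action and lowest for the far one. The vector $F_i^{(\la,\al_i)+1}\sigma_\la$ is again near-highest. It thus $q$-commutes with all $R_j$, and is determined by its value at $1$. This value vanishes, since its weight is negative. A similar argument applies to the far action. So $\sigma_\la$ generates a copy $\D^\la$ of $V_\la\otimes V_\la$. Its squared norm is $n_\la^{-1}$, and we identify it with $n_\la^{-1/2}v_\la^-\otimes v_\la$.

\emph{The vacuum.} The vectors $\Omega_\mu'=q^{(\mu,\mu)/2}\Omega_\mu$ satisfy $E_i^{\mathrm{near}}\Omega_\mu'=E_{i^*}^{\mathrm{far}}\Omega_{\mu+\al_i}'$. So the component of $\sum\Omega_\mu'$ in $\D^\la$ is a multiple of $\sum_vJv\otimes v$. The multiple is determined by $(\Omega_\la,\sigma_\la)=1$, and we obtain (2).

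A change of endpoint exchanges the two actions and preserves $\Omega$, whose components are symmetric and nonzero. This gives (3). The gluing form differs from the positive one by $(-1)^{(\rho,\mu+\mu')}$, which gives (4).

\emph{Completeness.} Multiplying by the Weyl denominator, one checks that
$$
\sum_\la n_\la q^{(\la,\la)}\ch_\la(z)=\sum_\mu q^{(\mu,\mu)}z^\mu .
$$
By (2), this says that the squared norms of the components of $\Omega_\mu$ add up to $1$. So $\Omega_\mu$ is the sum of its components.

These components have norm at most $|q|^{((\la,\la)-(\mu,\mu))/2}$, while the norm of an element of $U$ on $V_\la$ grows at most exponentially in $\la$. Hence the closure of $\bigoplus\D^\la$ contains $U\Omega_\mu$. By induction on height, the $\Omega_\mu$ generate $\D$ under the near action. This proves completeness. Part (1) follows from completeness and the bound.
\end{proof}

\subsection{The radical}

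\begin{lemma}\label{lem:labels}
\begin{enumerate}
\item A rational vector $\de$ of a triangle is orthogonal to the interior vertices if and only if it is a sum of vectors $r(\mu_1),r(\mu_2),r(\mu_3)$, one for each corner. These \emph{labels} $\mu_j$ are unique. The vector is integral if and only if the labels are weights which are congruent modulo the root lattice.
\item A vector of $\Gamma\otimes\mathbb Q$ lies in the radical if and only if it has this form in each triangle, and the labels of all corners at the same special point agree. The labels at the two ends of a boundary edge are then related by $w_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first the lattice of a word. By \eqref{eq:pairings}, $\de$ is orthogonal to the mutable vertices if and only if there is a $\mu$ with $\frac12(\al_{i_k},\de_{k-1}+\de_k)=(\al_{i_k},\mu)$ for all $k$. Equivalently,
\begin{equation}\label{eq:reflect}
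\mu-\de_k=s_{i_k}(\mu-\de_{k-1}).
\end{equation}
The solutions form a space of dimension $2|I|$. For a triangle the dimension is therefore $3|I|$.

Let $\de$ be a sum of three vectors $r(\mu_j)$, and let $\ell$ be a side with near and far labels $\mu,\mu'$. By \eqref{eq:pairings} and (T3),
\begin{equation}\label{eq:side}
\de|_\ell=\mu-w_0\mu',\qquad\ha{\de,e_{\ell,i}}=\pm\tfrac12(\al_i,\mu+w_0\mu').
\end{equation}
The signs are opposite for the two triangles at $\ell$. This proves uniqueness of the labels, and hence the first assertion by counting dimensions. It also proves (2).

For integrality, subtract an integral vector $r(\mu)$ at another corner so that $\de$ vanishes on the third side. The claim then follows from \eqref{eq:reflect}.
\end{proof}

We write $X_\de=\prod z_p^{\mu_p}\prod z_b^{\mu_b}$, where $\mu_b$ is the label of a chosen marked point on $b$.

\subsection{The doubled triangle}
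Define a formal tensor with three legs in $\D$ by
$$
D=\sum_\de\sum_\ga C(\ga+\de)\otimes C(\ga),
$$
where $\de$ runs over the integral vectors of Lemma~\ref{lem:labels}(1), and its labels are placed at the ends of the sides. Each entry of $D$ converges by Lemma~\ref{lem:corner}. By Lemma~\ref{lem:mut}(3), $D$ does not depend on the seed. Choose an apex, and contract the opposite leg with $u\in\D$. This gives an operator $D(u)\colon\D\to\D^*$, with the apex as near endpoint.

Similarly, a single letter gives an operator $\B_i$. It sends $A\in\D_{\mu',\mu}$ to the component of $B_iAB_i^\dagger$ with labels $(s_{i^*}\mu',\mu)$.

\begin{lemma}\label{lem:inv}
The operators $D(u)$ and $\B_j$ commute with the near action.
\end{lemma}

\begin{proof}
Both have the form $A\mapsto\sum_\ga M(\ga+\de)AM(\ga)^\dagger$, where $M$ satisfies the corner relations. The case of $\B_j$ and $E_i$ with $j\neq i$ is clear. In the other cases, Lemma~\ref{lem:row} lets us choose the seed so that $W_i=X_x$ is a monomial.

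Let $h=(\al_i,\mu)$, where $\mu$ is the apex label of $\de$. Then $\ha{\de,r_i-x}=\frac12(\al_i,\de_0)-h$, where $\de_0$ is the value of $\de$ on the first side. Raising $\mu$ by $\al_i$ replaces $\de$ by $\de+r_i$. So the commutator with $(q^{-1}-q)E_i$ is the difference of two convergent sums. One contains the left hand side of \eqref{eq:a} in the first factor, and the other contains that of \eqref{eq:b} in the second factor. Substitute the right hand sides, and shift $\ga$ by $x$ in the first sum. Both sums become
$$
\sum_\ga q^{\ha{x,\ga}-(h+(\al_i,\nu_m))/2}M(\ga+\de)AM(\ga-x)^\dagger .
$$
So the commutator vanishes. The statement for $F_i$ follows by applying $A\mapsto A^\dagger$.
\end{proof}

\begin{lemma}\label{lem:braid}
On $\D^\la$ we have $(q^2)_\infty\B_i=T_{i^*}\otimes1$.
\end{lemma}

\begin{proof}
The operator $\B_i$ and the far $E_{i^*}$, $F_{i^*}$ involve only the $L_i$-strings and the number $h=(\al_{i^*},\mu')$. So we may assume that $\mathfrak g=\mathfrak{sl}_2$. The bound in Proposition~\ref{prop:PW} makes all the sums below converge on $\D^l$. By Lemma~\ref{lem:inv}, $\B$ acts on the far factor.

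Lemma~\ref{lem:B} gives $(BL)_{st}=q^{s-t-1/2}B_{st}$ and $(L^\dagger B)_{st}=-q^{t-s-1/2}B_{st}$. It also gives $[B,L]_{st}=[B,L^\dagger]_{st}=q^{-s-t-1/2}B_{st}$. Substituting these in \eqref{eq:EF}, we find $F\B=-q^{h+1}\B E$ for the far action. The operator $T$ satisfies the same relation. It is therefore enough to compare them on $\sigma_l$. Euler's identity $\sum_ty^t/(q^2)_t=1/(y;q^2)_\infty$ gives
$$
(q^2)_\infty\B\sigma_l=(-1)^lq^{l/2}\sum_sq^s\sqrt{(q^2)_{s+l}/(q^2)_s}\;|s+l\rangle\langle s| .
$$
The last sum is a positive multiple of $L^l\sigma_l$, and hence of $(E^{\mathrm{far}})^l\sigma_l$. Its squared norm is $(1-q^{2l+2})^{-1}=\|\sigma_l\|^2$. This agrees with $Tv_{-l}=(-1)^lq^{l/2}v_l$.
\end{proof}

\begin{theorem}\label{thm:triangle}
We have
$$
D=(q^2)_\infty^{-N}\sum_\la\kappa_\la^{-1}\,\omega_\la\otimes\omega_\la\otimes\omega_\la,
$$
with one copy of $\omega_\la$ joining the two ends of sides which meet at each corner. In particular, the coefficients of $C$ tend to zero.
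\end{theorem}

\beg{proof}
Let $D'$ be the right hand side. Like $D$, it gives operators commuting with the near action, for every choice of apex.

Put $\Omega$ on one side. By Proposition~\ref{prop:polygon}(3), \eqref{eq:reflect} and Lemma~\ref{lem:braid},
$$
D(\Omega)=\B_{i_N}\cdots\B_{i_1}=(q^2)_\infty^{-N}T_{w_0}\otimes1 .
$$
By Proposition~\ref{prop:PW}, $D'(\Omega)$ is the same operator; the two contractions involved contribute $\zeta_\la^2=1$. The $\Omega_\mu$ generate $\D$ under the action at one end of this side. Invariance at the corresponding corner transfers that action to the adjacent side. Hence $D=D'$.

Since $\kappa_\la^{-1}\to0$, the entries of $D$ tend to zero. Among them are the sums of squares of the entries of $C$ with given indices on the three sides. Together with Lemma~\ref{lem:corner}, this proves the last assertion.
\end{proof}

In particular, $D(u)$ acts on the far factor of $\D^\la$ by a matrix $\hat u_\la\in\operatorname{End}V_\la$. We regard $\hat u=(\hat u_\la)$ as an operator on all finite-dimensional $U$-modules.

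\section{Wilson loops and the proof of the Main Theorem}\label{sec:wilson}

\subsection{Wilson loops}
Let $c$ be one of the curves in the Main Theorem, with color $V$. In each triangle it crosses, take the corner it cuts off as the apex. Number the vertices on each crossed edge from its left endpoint. Reading along $c$, we get a cyclic word. Call its letters \emph{positive} in the triangles where $c$ turns left, and \emph{negative} in the others.

A rational vector supported on the rows of these triangles is a cyclic sequence $\eta=(\eta_0,\dots,\eta_m=\eta_0)$. The skew form is \eqref{eq:form}, with the terms of negative letters taken with a minus sign.

\begin{defn}\label{def:H}
Let $U_k=\sum_jE_{i_k}^{(j)}$ if the $k$-th letter is positive, and $U_k=\sum_jF_{i_k}^{(j)}$ if it is negative. Here we use divided powers. Set
$$
H_V(c)=\sum_\eta\tr_V\big(U_m1_{\eta_{m-1}}\cdots1_{\eta_1}U_11_{\eta_0}\big)X_\eta .
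$$
\end{defn}

At $q=1$ this is the trace of monodromy in Fock--Goncharov coordinates \cite{FG06,FG06a}.

Let $\eta^-$ be the lowest weight of $V$. Enlarge the Cartan matrix by a node $0$ with $(\al_0,\al_i)=(\eta^-,\al_i)$. Let $\F_V$ be the part of degree one in $\theta_0$ of the corresponding algebra $\F$, and give $\theta_0$ the weight $\eta^-$. Then $\F_V$ has a positive form and operators $L_i,R_i$, $i\in I$, which satisfy \eqref{eq:boson}.

On $\bigcap_i\ker L_i^\dagger\subset\F_V$, the formulas
$$
q^{-1/2}(q-q^{-1})E_iv=\theta_iv-q^{(\al_i,\wt v)}v\theta_i,\qquad-q^{-1/2}(q-q^{-1})F_iv=R_i^\dagger v
$$
define an action of $U$. By the Serre relations, $\theta_0$ generates a copy of $V$. We have $\F_V=\F\theta_0\F=V\F$. Applying the $L_i^\dagger$ shows that $V\otimes\F\to\F_V$ is bijective and that the kernel above is exactly $V$.

By \eqref{eq:boson}, the map $\F\otimes V\to\F_V$, $u\otimes v\mapsto uv$, is an isometry intertwining the $L_i$. In the same way, $\F_V$ is an orthogonal sum of copies of $\F$ for the operators $R_i$.

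For a triangle where $c$ turns left, define an operator series on $\F_V$ by
$$
\widehat C(\ga)(uv)=\big(C(\ga-r(\wt v))u\big)v .
$$
For a right turn, use the decomposition for the $R_i$ in the same way. Let $\widehat Z$ be the state sum in which, along each curve $c$, the trace of the product of the $C$ over $\F$ is replaced by that of the $\widehat C$ over $\F_{V_c}$.

\begin{lemma}\label{lem:wilson}
We have $\widehat Z=HZ$.
\end{lemma}

\begin{proof}
Let $v\in V$ have weight $\eta$, and let $u\in\F_\nu$. Put $\xi=q^{-1/2}(q-q^{-1})$. The Leibniz rules give
\begin{align*}
L_i(vu)&=q^{(\al_i,\eta)}v\,L_iu+\xi(E_iv)u,& L_i^\dagger(vu)&=q^{-(\al_i,\eta)}v\,L_i^\dagger u,\\
R_i(vu)&=v\,R_iu,& R_i^\dagger(vu)&=v\,R_i^\dagger u-\xi q^{-(\al_i,\nu)}(F_iv)u .
\end{align*}
Let $B_i'$ be defined like $B_i$, with $R_i$ in place of $L_i$. Split the dilogarithms in \eqref{eq:B} using $\Psi(a+b)=\Psi(b)\Psi(a)$. Since $\psi_jq^{j^2/2}\xi^jE_i^j=E_i^{(j)}$, we obtain
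\begin{align*}
B_i(vu)&=\sum_{j,t}q^{t(\al_i,\eta)+tj}(E_i^{(j)}v)(B_{i,t}u),\\
B_i'(vu)&=\sum_{j,t}q^{-j(\al_i,\nu)-tj}(F_i^{(j)}v)(B_{i,t}'u).
\end{align*}
Now identify $v\otimes u$ with $q^{(\eta,\nu)/2}vu$. The two powers of $q$ become $q^{\pm\ha{(\eta,\eta'),(\nu,\nu')}}$, where primes denote the output weights and the form is \eqref{eq:form}.

So for a fan whose outer sides carry $1\in\F$, passing from $\F$ to $\F_V$ amounts to left multiplication by the matrix $\sum_\eta1_{\eta_m}U_m\cdots U_11_{\eta_0}X_\eta$ of its word. By Proposition~\ref{prop:word}(3), the entries of this matrix are given, independently of the word, by polynomials in the $W_i$ and the $X_{r(\mu)}$.

Apply this to a fan of two triangles, flip, and remove the ear, as in Lemma~\ref{lem:corner}. This is legitimate because $\widehat C$ is a sum of shifts of $C$ by vectors orthogonal to the interior vertices. We conclude that $\widehat C$ is the product of the matrix of the triangle with $C$. Taking the trace along each curve proves the lemma.
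\end{proof}

\subsection{The doubled annulus}
Define $\D_V$ like $\D$, using operators from $\F$ to $\F_V$, with the left endpoint as the near one. Lemma~\ref{lem:actions} applies to it without change.

For each of the two actions separately, $\D_V$ is an orthogonal sum of copies of $\D$. For the far action these copies are indexed by a weight basis $v$ of $V$, and the near label is shifted by $\wt v$. By Proposition~\ref{prop:PW}, the completion of $\D_V$ is therefore the orthogonal sum of its isotypic components for the far action. The component of type $\la'$ is finite-dimensional, and by part (1) of that proposition it is stable under the near action. Its character is $\ch_{\la'}\otimes\ch_{\la'}\ch_V$. Hence $V_{\la'}\otimes V_\la$ occurs in the completion with multiplicity $[V_{\la'}\otimes V:V_\la]$.

Consider the tensor $\sum\widehat C(\ga+\de)\otimes C(\ga)$ of a left turn, with $u$ on its third side. On each of these copies of $\D$ it is the operator $D(u)$. So it acts on $\D_V$ by $\hat u$, through the far action. Similarly, a right turn acts through the near action. Let $u_1,u_2,\dots$ be placed on the right boundary of the annulus of crossed triangles, and $u_1',u_2',\dots$ on its left boundary. Then the doubled annulus evaluates to
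\begin{equation}\label{eq:annulus}
\sum_{\la',\la}[V_{\la'}\otimes V:V_\la]\;\tr_{V_{\la'}}(\cdots\hat u_2\hat u_1)\;\tr_{V_\la}(\cdots\hat u_2'\hat u_1').
\end{equation}

\subsection{Proof of the Main Theorem}
By Theorem~\ref{thm:triangle}, the coefficients of $C$ tend to zero. The same is then true of $\widehat C$, $Z$ and $\widehat Z$. Each $\Delta(z_p)$ lies in $1+q\Z[z_p][[q]]$. So Theorem~\ref{thm:statesum} and Lemma~\ref{lem:wilson} show that the coefficients of $\E$ and $H\E$ tend to zero, and that
\begin{equation}\label{eq:last}
\Tr(H\E\overline\E)=\frac{(q^2)_\infty^{\rk\Gamma-f}}{\prod_p\Delta(z_p)\Delta(z_p^{-1})}\sum_\de X_\de\sum_\ga\widehat Z(\ga+\de)Z(\ga),
\end{equation}
where $\de$ runs over the radical. By Lemma~\ref{lem:labels}, the double sum is the contraction of the doubled triangles along the edges. The vector $\Omega$ is placed on each boundary edge, and one factor $z^\mu$ is inserted for each puncture and each boundary component. We compute this contraction in the basis of Proposition~\ref{prop:PW}.

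Suppose first that there are no curves. Let there be $n_t$ triangles, $n_e$ interior edges and $n_m$ boundary edges. By Theorem~\ref{thm:triangle}, all triangles carry the same $\la$. Around a special point, the copies of $\omega_\la$ and of $\{\,,\}$ cancel, leaving a single strand of $V_\la$. At a puncture this strand closes up and gives $\ch_\la(z_p)$. Along a boundary component the strands are joined through the vectors $\Omega$, and give $\tr(z_bT_{w_0}^{m_b})$. The remaining scalar is
$$
(q^2)_\infty^{-Nn_t}\,\kappa_\la^{n_m-n_t}\,\zeta_\la^{n_e+n_m}=(q^2)_\infty^{-Nn_t}\,(\zeta_\la n_0\dim_qV_\la)^{\chi(S)} .
$$
Here we have used $3n_t=2n_e+n_m$ and $\chi(S)=n_t-n_e$.

In the presence of curves, apply \eqref{eq:annulus} to each of them. Each of its two traces is what one obtains by arranging the corresponding triangles in a closed fan about a new puncture, and omitting the strand around that puncture. So the computation above applies to each region $\Sigma$ separately. The regions are coupled only by the multiplicities in \eqref{eq:annulus}.

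Finally, $\sum_\Sigma\chi(\Sigma)=\chi(S)$, and
$$
\rk\Gamma=n_t(N-|I|)+n_e|I|=Nn_t-|I|\chi(S).
$$
Substituting into \eqref{eq:last} gives \eqref{eq:main}. \qed

\end{document}
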